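\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\eps{\varepsilon}
\def\dif{\mathrm{d}}
\def\e{\mathrm{e}}
\def\1{\mathbf{1}}
\def\mR{\mathbb{R}}
\def\mT{\mathbb{T}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\Pe{\mathbf{P}^{\rm eq}}
\def\Pid{\mathbf{P}^{\rm id}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\allowdisplaybreaks

\begin{document}

\title[The Boltzmann equation from hard spheres with vanishing noise]{Global derivation of the Boltzmann equation from hard spheres with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

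\begin{abstract}
Consider $N$ elastic spheres of diameter $\eps$ on the $d$-dimensional torus, in the scaling
$$
N\eps^{d-1}=1,
$$
whose velocities are perturbed by a Gaussian noise of intensity $\nu$ with $\eps^2\ll\nu\ll1$. We show that on every time interval all limit points of the empirical measure are renormalized solutions of the hard-sphere Boltzmann equation in the sense of DiPerna and Lions. Every initial density with finite energy and entropy is allowed, and no regular solution is assumed to exist.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$. The Boltzmann equation for hard spheres on $\mT^d\times\mR^d$ is
\begin{align}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f):=Q^+(f,f)-Q^-(f,f),\qquad f(0)=f_0,
\end{align}
where $B=B(v,v_*,\omega):=(\omega\cdot(v-v_*))_+$ for $\omega\in\mathbb S^{d-1}$, and
\begin{gather*}
Q^+(f,g):=\iint Bf(v')g(v_*')\dif\omega\dif v_*,\quad Q^-(f,g):=fLg,\quad Lg:=\iint Bg(v_*)\dif\omega\dif v_*,\\
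v':=v-(\omega\cdot(v-v_*))\omega,\qquad v_*':=v_*+(\omega\cdot(v-v_*))\omega.
\end{gather*}
It is meant to describe $N$ spheres $Z_i=(X_i,V_i)$ of diameter $\eps=N^{-1/(d-1)}$. These move in straight lines, and when $X_j-X_i=\eps\omega$ with $B(V_i,V_j,\omega)>0$, their velocities jump from $(v,v_*)=(V_i,V_j)$ to $(v',v_*')$.

\medskip

Lanford \cite{La} justified \eqref{BE} for a fraction of the mean free time (see also \cite{GST}). Illner and Pulvirenti \cite{IP} did so for all times for a rare cloud expanding in the whole space. Deng, Hani and Ma \cite{DHM1,DHM2} reached any time interval on which \eqref{BE} has a regular solution with Gaussian bounds. For large data, however, the global solutions provided by the existence theory are the renormalized solutions of DiPerna and Lions \cite{DL}, and it is a long-standing problem to obtain them from the motion of spheres. The closest result known to us is due to Rezakhanlou \cite{Re}. He derives renormalized solutions after changing the collision mechanism: his particles may pass through each other, and a nearby pair collides only at random. Another way to introduce randomness, used by Olla, Varadhan and Yau \cite{OVY} for the Euler limit, is to keep the mechanical interaction and add a noise which disappears from the limit equation. In the mean-field regime, velocity noise has been used to treat Coulomb forces \cite{BJS,FW}. There each interaction is weak, while here one collision changes a velocity by an amount of order one.

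\medskip

Our aim is to solve the global derivation problem for true hard-sphere collisions in the presence of a vanishing noise. At the times $k\theta$, $k\geq1$, every velocity receives a \emph{kick}
\begin{align}\label{kick}
V_i\longrightarrow cV_i+\alpha\zeta_{i,k},\qquad c:=\e^{-\nu\theta},\quad\alpha:=\sqrt{1-c^2},
\end{align}
where the $\zeta_{i,k}$ are independent standard Gaussian vectors, independent of $Z(0)$. This is one step of a Langevin thermostat with friction $\nu$, and the step $\theta$ may be arbitrarily small. Let $M$ be the standard Gaussian density on $\mR^d$. Let $G_N$ be the Gibbs measure, that is, $(M(v)\dif x\dif v)^{\otimes N}$ conditioned on $|x_i-x_j|\geq\eps$ for $i\neq j$. Put
$$
\mu^N_t:=\frac1N\sum_i\delta_{Z_i(t)},\qquad\cE(t):=\frac1N\sum_i|V_i(t)|^2.
$$
We assume that, as $N\to\infty$,
\begin{enumerate}
\item[{\bf (H$^\nu$)}] $\theta\to0$, $\nu\to0$ and $\nu/\eps^2\to\infty$.
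\item[{\bf (H$^0$)}] $\mu^N_0\to f_0$ weakly in probability. The law of $Z(0)$ has a density $F_N$ with respect to $G_N$, and $\bP(F_N(Z(0))>\e^{\kappa N})\to0$ for some $\kappa>0$.
\end{enumerate}
Write $f^\#(t,x,v):=f(t,x+tv,v)$. Following \cite{DL}, a function $f\geq0$ is a \emph{mild solution} of \eqref{BE} on $[0,T]$ if, for almost all $(x,v)$, both $Q^\pm(f,f)^\#$ are integrable in time and $f^\#(t)=f_0+\int_0^tQ(f,f)^\#\dif s$.

\begin{theorem}\label{main}
Assume {\bf (H$^\nu$)} and {\bf (H$^0$)}, and let $T>0$. The laws of $(\mu^N_t)_{t\leq T}$ are tight in the Skorokhod space of probability-valued paths. Under every limit law, almost surely $\mu_t=f(t,x,v)\dif x\dif v$, and the following assertions hold.
\begin{enumerate}[{\rm(i)}]
\item $f\in C([0,T];L^1)$, $f(0)=f_0$, and $H(f(t)|M):=\int f(t)\log(f(t)/M)\leq\kappa$ for all $t$.
\item $f$ is a mild solution of \eqref{BE}. It is also a renormalized solution: $Q^\pm(f,f)/(1+f)\in L^1_{loc}$, and in the sense of distributions
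\begin{align}\label{ren}
(\partial_t+v\cdot\nabla_x)\log(1+f)=\frac{Q(f,f)}{1+f}.
\end{align}
\item Suppose in addition that $\cE(0)\to\int|v|^2f_0$ in probability, and that \eqref{BE} has a mild solution $\bar f$ on $[0,T]$ with $\sup_{t,x}\int(1+|v|^3)\bar f\dif v<\infty$. Then $f=\bar f$, so $\mu^N\to\bar f$ in probability.
\end{enumerate}
\end{theorem}

\begin{example}\rm
Let $f_0\leq CM$, and let $Z(0)$ have the law $f_0^{\otimes N}$ conditioned on non-overlapping. The conditioning event has probability at least $(1-C'N\eps^d)^N=\e^{-o(N)}$. By the theorems of Sanov and Cram\'er, {\bf (H$^0$)} holds for every $\kappa>H(f_0|M)$, and $\cE(0)\to\int|v|^2f_0$. For any probability density with $H(f_0|M)<\infty$, the same is true if $f_0$ is replaced by the normalization of $f_0\wedge(R_NM)$, with $R_N\to\infty$ slowly enough. Thus all data of finite energy and entropy are covered, and then $H(f(t)|M)\leq H(f_0|M)$.
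\end{example}

\begin{remark}\rm
Some noise is needed under {\bf (H$^0$)}, because the bound on $F_N$ survives the hard-sphere flow and the reversal of all velocities. In a mean free time the noise displaces a sphere by about $\sqrt\nu$, so {\bf (H$^\nu$)} asks only that this be large compared with the diameter. We do not prove that this threshold is sharp, nor do we prove the entropy inequality with its dissipation term. The case $\nu=0$ with factorized large data is not settled here.
\end{remark}

Our two-process estimate, Lemma \ref{kry}, is similar in spirit to one of R\"ockner and Zhang \cite[Lemma 2.7]{RZ}. They estimate a singular function of two independent processes through one-particle Krylov bounds and duality. This lets them pass to the limit in an interaction that is not weakly continuous in the law. Our interaction is carried by the surface $|x_i-x_j|=\eps$, and the spheres are not independent. But until its next collision a sphere has no effect on the others, so it can be deleted and compared with an independent system. Related deletions appear in \cite{Sz,JTT}. Iterating our two-process estimate about $N$ times gives bounds at equilibrium which are strong enough to be transferred to our initial data, as in the superexponential estimates of \cite{KOV}.

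These bounds show that a collision which ends a long free flight is isolated in time. By reversibility, the same holds for a collision which begins one. This second fact identifies the gain term, and plays the role that entropy dissipation has in \cite{DL}. The noise is used only to compute the rate of isolated collisions. That step also uses velocity averaging \cite{GLPS}, as does \cite{Re}.

\medskip

Section 2 contains the Krylov type estimate and its iteration. Section 3 applies them to count collisions. Section 4 proves molecular chaos on a short time interval, and Section 5 identifies the limit and proves Theorem \ref{main}. We use the following conventions.
\begin{itemize}
\item $T$ is fixed, $[N]:=\{1,\dots,N\}$, and limits are as $N\to\infty$ unless stated otherwise. Constants $C$ do not depend on $N$.
\item $\cF_t$ is generated by $Z(0)$ and the kicks up to time $t$.
\item ``With high probability'' means with $\bP$-probability tending to one.
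\item $\gamma_r$ is the centered Gaussian density with covariance $r^2\mathrm I$, periodized on $\mT^d$.
\item $Z_i^\#(t):=(X_i(t)-tV_i(t),V_i(t))$, and $\mu_t^{N\#}$ is the empirical measure of these points.
\end{itemize}

\section{Preliminaries}

We recall Alexander's theorem (see \cite[Chapter 4]{GST}). For almost every initial configuration the hard-sphere flow is global, and has locally finitely many collisions, all binary and non-grazing. The flow is reversible and preserves the Lebesgue measure and the kinetic energy. Since the kicks preserve absolute continuity, our system and all its subsystems are almost surely well defined.

Let $\Pe$ be the law corresponding to $F_N=1$, so that $\bP=F_N(Z(0))\Pe$. The flow and the kicks both preserve $G_N$ and are reversible. Hence under $\Pe$ each $Z(t)$ has the law $G_N$, and $(X(T-t),-V(T-t))$ is an equilibrium process of the same kind with shifted kick times. None of our estimates depends on this shift.

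\begin{definition}
A sequence of events $A_N$ is called rare if
$$\limsup_N N^{-1}\log\Pe(A_N)<-\kappa.$$
\end{definition}

By {\bf (H$^0$)}, $\bP(A_N)\leq o(1)+\e^{\kappa N}\Pe(A_N)$. Thus rare events fail with high probability. Finite unions of rare events are rare.

Fix a time $s$. The \emph{data} of sphere $i$ are $Z_i(s)$ and its kicks after $s$. Let $\Pid$ be the law under which these data are independent, with $Z_i(s)$ distributed according to $M\dif x\dif v$. The normalizing constant of $G_N$ is at least $(1-CN\eps^d)^N$, and $N\eps^d=\eps\to0$. Therefore, on events determined by the data,
\begin{align}\label{ideal}
\Pe\leq\e^{o(N)}\Pid.
\end{align}
For $S\subset[N]$, let $Z^S$ be the evolution of the spheres in $S$ when all others are deleted at time $s$. It is a function of the data of $S$. Conditions involving $Z^S$ are regarded as false if these spheres overlap at time $s$. The \emph{ghost} of $i$ launched at $s$ is $(\bar X_i,\bar V_i):=Z^{\{i\}}$. It coincides with sphere $i$ until the first collision of $i$ after $s$.

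\begin{lemma}\label{energy}
\begin{enumerate}[{\rm(i)}]
\item There is an $E_0$ such that $\{\sup_{t\leq T}\cE(t)>E_0\}$ is rare. Moreover $\sup_{t\leq T}\cE(t)-\cE(0)\to0$ in $\bP$-probability.
\item Let $\Delta_i$ be the largest oscillation of $Z_i^\#$ over an interval of $[0,T]$ in which $i$ does not collide. Then $N^{-1}\sum_i\Delta_i\to0$ in $\bP$-probability.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Collisions conserve $\cE$, and
$$\bE\,\e^{|cv+\alpha\zeta|^2/4}\leq(1-\alpha^2/2)^{-d/2}\e^{|v|^2/4},\qquad\alpha^2\leq2\nu\theta.$$
By the maximal inequality for supermartingales, under both $\bP$ and $\Pe$ the probability that $\sup_t\cE(t)-\cE(0)>\eta$ is at most $\e^{-\eta N/4+C\nu N}$. Also $\Pe(\cE(0)>E)\leq2^{dN/2}\e^{-EN/4}$.

(ii) Let $D_i(t):=\sum_{k\theta\leq t}(\alpha\zeta_{i,k}-(1-c)V_i(k\theta-))$. Summation by parts gives $\Delta_i\leq C\sup_t|D_i(t)|$. The Gaussian part of $D_i$ has expected supremum at most $C\sqrt\nu$. The other part, averaged over $i$, is at most $C\nu\sup_t\cE(t)^{1/2}$.
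\end{proof}

Let $x(t),x_*(t)$ be continuous piecewise linear paths in $\mT^d$ with velocities $v(t),v_*(t)$. An \emph{encounter} of $x$ with $x_*$ is a pair $(t,\omega)$ such that $x_*(t)-x(t)=\eps\omega$ and $B(v(t),v_*(t),\omega)>0$. The next lemma is our Krylov estimate for two independent paths.

\begin{lemma}\label{kry}
Let $w$ be a random vector in $\mT^d$ with density $p$, and let $F\geq0$ be Borel. The expected sum of $F(t,\omega)$ over the encounters of $x$ with $x_*+w$ equals
\begin{align}\label{area}
\eps^{d-1}\iint F(t,\omega)B(v(t),v_*(t),\omega)\,p(x(t)-x_*(t)+\eps\omega)\dif\omega\dif t.
\end{align}
In particular, let $x$ be random, independent of $x_*$, and have a translation invariant law. Then, given $x_*$, its encounters have intensity $N^{-1}\bE B(v(t),v_*(t),\omega)\dif\omega\dif t$. Any translation invariant condition on $x$ may be inserted in this expectation.
\end{lemma}

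\begin{proof}
The map $(t,\omega)\mapsto x(t)-x_*(t)+\eps\omega$ has Jacobian $\eps^{d-1}|\omega\cdot(v-v_*)|$, so \eqref{area} is the area formula. For the last assertions take $p=1$.
\end{proof}

\begin{lemma}\label{iter}
Fix $s<u$ and $p\in\{1,2\}$. For all disjoint $A,S\subset[N]$ with $|A|=p$, let $\cT(A,S)\subset(s,u]$ be a random finite set determined by the data of $A\cup S$. Suppose that under $\Pid$, given the data of $S$, the intensity of $\cT(A,S)$ is at most $\lambda N^{1-p}\dif t$. Consider the event that there are disjoint $p$-sets $A_1,\dots,A_k$ and times $t_1\leq\dots\leq t_k$ with
\begin{align}\label{chain}
t_l\in\cT(A_l,S_l),\qquad S_l:=[N]\setminus(A_l\cup\dots\cup A_k),\qquad l=1,\dots,k.
\end{align}
Its $\Pe$-probability is at most $\e^{o(N)}(\e\lambda(u-s)N/k)^k$. In particular, if $k=\lceil\eta N\rceil$, it is rare whenever $\lambda(u-s)$ is small enough in terms of $\eta$ and $\kappa$.
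\end{lemma}

\begin{proof}
Fix $A_1,\dots,A_k$. For $l<k$, the set $\cT(A_l,S_l)$ depends only on the data of $S_{l+1}\subset S_k$. We may therefore integrate out the data of $A_k$, then those of $A_{k-1}$, and so on. The expected number of increasing sequences satisfying \eqref{chain} is at most $(\lambda N^{1-p}(u-s))^k/k!$. There are at most $N^{pk}$ choices of the sets. Now use \eqref{ideal} and $k!\geq(k/\e)^k$.
\end{proof}

\section{Estimates for the number of collisions}

In this section we show that collisions rarely come in quick succession. The lower bound on $\nu$ is not used.

\begin{proposition}\label{count}
Let $\eta,R>0$ and $s\in[0,T)$. For all sufficiently small $h>0$ the following events are rare. Only collisions in $[0,T]$ are considered.
\begin{enumerate}[{\rm(i)}]
\item More than $\eta N$ spheres collide during some interval of length $h$.
\item For more than $\eta N$ spheres, the first collision after $s$, at a time $t$, either has $B\leq h$ or is with a sphere that has collided during $(s\vee(t-h),t)$.
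\item There are more than $\eta N$ pairs whose two members have their first collision after $s$ with each other, and one of them collides again within time $h$.
\item For a given partition of $[s,T]$ of mesh at most $h$, more than $\eta N$ spheres have, before their first collision after $s$, an encounter at relative speed at most $R$ with the ghost of another sphere launched at the latest partition point.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{energy} we may work on $\{\sup_t\cE(t)\leq E_0\}$. In each set $\cT(A,S)$ below we keep only times at which $\sum_{j\in S}|V^S_j|^2\leq E_0N$.

(i) It suffices to treat one interval $(s,s+2h]$, since finitely many of these cover all intervals of length $h$. Among the spheres colliding in it, we can select at least half so that no two have their first collision with each other. Call $k$ of them $A_1,\dots,A_k$, in the order of their first collision times $t_l$. During $(s,t_l)$ the spheres $A_l,\dots,A_k$ do not collide, so those in $S_l$ follow $Z^{S_l}$. The partner of $A_l$ belongs to $S_l$, by the selection. Thus \eqref{chain} holds, where $\cT(A,S)$ is the set of encounter times of the ghost $A$ with the spheres of $Z^S$. By Lemma \ref{kry} its intensity is at most
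$$
\frac CN\sum_{j\in S}(1+|V_j^S(t)|)\leq C(1+\sqrt{E_0}).
$$
Lemma \ref{iter} applies when $h$ is small.

(ii) Let $\beta>0$. By (i), for small $h$ we may assume that at most $\beta N$ spheres collide in any interval of length $h$. Argue as in (i) on $(s,T]$, but keep only two kinds of encounters. The first kind has $B\leq h$. The second kind is with a sphere of $Z^S$ that has collided during $(s\vee(t-h),t)$, at a time $t$ when there are at most $\beta N$ such spheres. By Lemma \ref{kry} and the Cauchy--Schwarz inequality, the intensity is at most $C(h+\beta+\sqrt{\beta E_0})$. Choose $\beta$ small, and then $h$.

(iv) Order the spheres in question by the times $t_l$ of their first such encounter. The ghost met by $A_l$ belongs to a sphere which has collided between the latest partition point and $t_l$. Otherwise the encounter would be a real collision. Hence this sphere is in $S_l$, and its ghost can be computed from the data of $S_l$. As in (ii), we may assume that at most $\beta N$ ghosts are eligible at any time. The intensity is then at most $CR\beta$.

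(iii) The pairs are disjoint, and we use $p=2$. Consider the first later collision that involves a member of the pair. There are two cases, one of which occurs for at least half of the pairs.

Suppose that this collision is again between the two members. Let $\cT(A,S)$ consist of the first collision time of $Z^A$, provided that a second one follows within time $h$. The first collision is an encounter of two ghosts. So the intensity is at most
$$N^{-1}\iiint B\,\pi_N\,M(v)M(v_*)\dif\omega\dif v\dif v_*,$$
where $\pi_N(v,v_*,\omega)$ bounds the conditional probability of the return. Just after the collision, the relative position is $\eps\omega$ and the relative velocity has $\omega$-component $B>0$. Assume that $|v-v_*|\leq1/(8h)$, and that during the next time $h$ the kicks change the relative velocity by less than $B/2$. Then the $\omega$-component of the relative position increases, and the pair cannot go around the torus, so there is no return. Since $\nu\to0$, we get $\limsup_N\pi_N\leq\1_{\{|v-v_*|>1/(8h)\}}$. By dominated convergence, the intensity is at most $\lambda/N$ with $\lambda$ as small as we wish, if $h$ is small and $N$ is large.

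Suppose instead that this collision involves a third sphere. Order the pairs by its time $t_l$, after discarding at most half of them so that no two meet each other at these times. Before $t_l$ the pairs $A_l,\dots,A_k$ are isolated from the rest. So \eqref{chain} holds, where $\cT(A,S)$ consists of the times, within $h$ after the first collision of $Z^A$, at which a sphere of $Z^A$ encounters a sphere of $Z^S$. The law of $Z^A$ is translation invariant. By Lemma \ref{kry} the intensity is at most
$$
C(1+\sqrt{E_0})\,\bE^{\rm id}\Big[1+\sum_{i\in A}|V_i^A(t)|\,;\ Z^A\text{ first collides in }[t-h,t)\Big].
$$
Given that first collision, the expectation of $\sum_{i\in A}|V^A_i(t)|^2$ exceeds its value at the collision by at most $2d$. A second use of Lemma \ref{kry}, for the two ghosts, bounds the last expectation by $Ch/N$. Lemma \ref{iter} again applies.
\end{proof}

Divide $[0,T]$ into $2^n$ equal intervals, the \emph{cells of level $n$}. At a given collision, a sphere is called \emph{$n$-old} if this is its first collision in the current cell of level $n$. It is called \emph{$n$-lasting} if this is its last one. Both properties persist when $n$ increases.

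\begin{corollary}\label{iso}
For every $n$ and $\eta>0$ there is an $n'\geq n$ such that the following holds with high probability. Among the collisions in which some sphere is $n$-old or $n$-lasting, all but $\eta N$ are such that both spheres are $n'$-old and $n'$-lasting.
\end{corollary}

\begin{proof}
Consider first the collisions with an $n$-old sphere. Apply Proposition \ref{count}(ii) at the $2^n$ left endpoints of the cells. It gives $n_1\geq n$ such that, outside a rare event, both spheres are $n_1$-old in all but $\eta N/4$ of these collisions. Next apply Proposition \ref{count}(iii) at the $2^{n_1}$ left endpoints of level $n_1$. It gives $n'\geq n_1$ such that both spheres are also $n'$-lasting, with at most $\eta N/4$ further exceptions. Time reversal exchanges ``old'' and ``lasting'', and rarity is defined through $\Pe$. So the same conclusion holds for the collisions with an $n$-lasting sphere.
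\end{proof}

\section{Molecular chaos on a short time interval}

In this section we fix $R\geq1$ and a continuous function $\varphi(t,x,v,v_*,\omega)$ with values in $[0,1]$ and compact support in
$$
O_R:=\{|v|<R,\ |v_*|<R,\ B>0\}.
$$
We also fix $(s,u]\subset(0,T]$ with $u-s\leq1/(12R)$. All ghosts are launched at $s$. Put
$$
\ell:=\theta^{1/2}\vee(\eps^2/\nu)^{1/4},\qquad I:=(s+\ell,u].
$$
Then $\ell\to0$, $\theta/\ell\to0$ and $\nu\ell^3/\eps^2\to\infty$.

We first extract a random translation from the noise. Let $\zeta_q$ be the kicks of one ghost at the times $t_q\in(s,s+\ell]$. They contribute $\alpha\sum a_q\zeta_q$ to $\bar X(s+\ell)$ and $\alpha\sum b_q\zeta_q$ to $\bar V(s+\ell)$, where
$$a_q=(s+\ell-t_q)(1+O(\nu)),\qquad b_q=1+O(\nu).$$
The component $a^\perp$ of $(a_q)$ orthogonal to $(b_q)$ satisfies $|a^\perp|^2\asymp\ell^3/\theta$. Set $r:=\alpha|a^\perp|$ and $\xi:=\sum a_q^\perp\zeta_q/|a^\perp|$. Then $r^2\asymp\nu\ell^3$, so that $r\to0$ and $r/\eps\to\infty$. For $t\in I$,
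\begin{align}\label{shift}
\bar X_i(t)=Y_i(t)+r\xi_i,\qquad\bar V_i(t)=\dot Y_i(t),
\end{align}
where $Y_i$ is a function of $Z_i(s)$, of $\sum b_q\zeta_q$ and of the later kicks. Hence, under $\bP$, the $\xi_i$ are independent standard Gaussian vectors, independent of $\cG:=\cF_s\vee\sigma(Y_1,\dots,Y_N)$.

Let $y_i:=(Z_i(s),Y_i,\xi_i)$, and let $m$ be its law under $\Pid$. We write $y=(x,v,Y,\xi)$ and $\bar X=Y+r\xi$. Under $m$, the point $x$ is uniform and independent of $(v,Y-x,\xi)$. Call $y$ \emph{tame} if $|\dot Y(t)-v|\leq\nu^{1/4}$ on $I$. Given $v$, the probability of this tends to one, locally uniformly in $v$.

If $y_i$ and $y_j$ are tame and $i\neq j$, let $e_{ij}$ be the sum of $\varphi(t,\bar X_i,\bar V_i,\bar V_j,\omega)$ over the encounters of ghost $i$ with ghost $j$ during $I$. Otherwise let $e_{ij}:=0$. By \eqref{area}, $\bE[e_{ij}|\cG,\xi_i]=K_N(y_i,y_j)/N$ for $i\neq j$, where
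$$
K_N(y,y_*):=\1_{\{y,y_*\text{ tame}\}}\int_I\!\int(\varphi B)(t,\bar X,\dot Y,\dot Y_*,\omega)\,\gamma_r(\bar X-Y_*+\eps\omega)\dif\omega\dif t.
$$
With $b:=\int\varphi B\dif\omega$, we compare $K_N$ with the bounded continuous kernel
$$
K^\delta(y,y_*):=\int_s^ub(t,x+(t-s)v,v,v_*)\,\gamma_\delta(x-x_*+(t-s)(v-v_*))\dif t.
$$
Integrating in $x$, we find a constant $C_0$, independent of $N$ and $\delta$, such that
\begin{align}\label{col}
\sup_{y_*}\int(K_N+K^\delta)(y,y_*)\,m(\dif y)\leq C_0.
\end{align}

\begin{lemma}\label{small}
For large $N$ we have $0\leq e_{ij}\leq1$. Both $\bE[e_{ij}|\cG,\xi_i]$ and $\bE[e_{ij}|\cG,\xi_j]$ are at most $\varrho_N:=C(\eps/r)^{d-1}$, which tends to zero. Also $K_N\leq N\varrho_N$.
\end{lemma}

\begin{proof}
Let $c_0>0$ be a lower bound for $B$ on the support of $\varphi$. For tame paths, the relative velocity varies by at most $4\nu^{1/4}$ over $I$. All the quantities in question vanish unless its length is between $c_0$ and $2R$ at some time. In that case the relative path has length at most $1/4$, and it advances in a fixed direction at speed at least $c_0/2$. Consequently
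$$\sup_x\int_I\gamma_r(x+Y_i-Y_j)\dif t\leq Cr^{1-d},$$
and \eqref{area} gives the bounds involving $\varrho_N$.

Suppose that two encounters $(t_1,\omega_1)$, $(t_2,\omega_2)$ with $t_1<t_2$ contribute to $e_{ij}$. Then $\eps(\omega_2-\omega_1)=-(t_2-t_1)w$, where $w$ is the mean of $\bar V_i-\bar V_j$ over $[t_1,t_2]$. But $\omega_2\cdot(\omega_2-\omega_1)\geq0$, while $\omega_2\cdot w\geq c_0-4\nu^{1/4}>0$. So at most one encounter contributes.
\end{proof}

For a kernel $W$, let $\|W\|_\square$ be the supremum of $|\iint\psi(y)\psi_*(y_*)W\dif m\dif m|$ over $|\psi|,|\psi_*|\leq1$. It is at most $\|W\|_{L^1(m\otimes m)}$.

\begin{lemma}\label{cut}
$\lim_{\delta\to0}\limsup_N\|K_N-K^\delta\|_\square=0$.
\end{lemma}

\begin{proof}
For $\sigma>0$ let
$$\tilde K_\sigma(y,y_*):=\int_Ib(t,\bar X(t),v,v_*)\gamma_\sigma(\bar X(t)-Y_*(t))\dif t.$$
Integrate first in $x_*$, and use the uniform continuity of $\varphi B$ and the bound $\|\gamma_r(\cdot+\eps\omega)-\gamma_r\|_1\leq C\eps/r$. This gives $K_N-\tilde K_r\to0$ in $L^1(m\otimes m)$. Bounded convergence gives $\tilde K_\delta-K^\delta\to0$ in the same norm. It remains to estimate $\|\tilde K_r-\tilde K_\delta\|_\square$.

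A uniform change of $b$ by $\eta$ changes each $\tilde K_\sigma$ by at most $\eta$ in $L^1(m\otimes m)$. So we may assume that $b=b_0(t,x)b_1(v)b_2(v_*)$ with bounded factors. Let $\rho(t,\cdot)$ be the density of the image of $\psi b_1m$ under $\bar X(t)$. Let $\rho_*(t,\cdot)$ be that of $\psi_*b_2m$ under $Y(t)$. Both are bounded, and
\begin{align}\label{bil}
\iint\psi\psi_*(\tilde K_r-\tilde K_\delta)\dif m\dif m=\int_I\!\int b_0\,\rho\,\big((\gamma_r-\gamma_\delta)*\rho_*\big)\dif x\dif t.
\end{align}
Put $q(t):=Y(t)-x$, and let $\hat\phi_k$ be the Fourier coefficients of $\psi_*b_2$ in $x$. Then $\hat\rho_*(t,k)=\bE[\hat\phi_k\e^{-2\pi\mathrm ik\cdot q(t)}]$. Under $m$ the ghost velocity is a centered Gaussian process with covariance at least $\mathrm I/2$ between any two times of $I$, for large $N$. Thus
$$
|\bE\,\e^{-2\pi\mathrm ik\cdot(q(t)-q(t'))}|\leq\e^{-\pi^2|k|^2(t-t')^2}.
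$$
The expectation on the left is the kernel of $\mathsf T\mathsf T^*$, where $\mathsf T:\hat\phi_k\mapsto\hat\rho_*(\cdot,k)\in L^2(I)$. Schur's test gives $\|\mathsf T\|^2\leq C/|k|$ for $k\neq0$. By Parseval's identity,
$$\sum_k|k|\int_I|\hat\rho_*(t,k)|^2\dif t\leq C.$$
Since $|\hat\gamma_r(k)-\hat\gamma_\delta(k)|^2\leq C\delta|k|$ for $r\leq\delta$, the expression \eqref{bil} is at most $C\sqrt\delta$ in absolute value.
\end{proof}

The next lemma carries this estimate from the measure $m$ to the particles. Define
$$
\Phi_i:=\frac1N\sum_{j\neq i}K_N(y_i,y_j),\qquad\Phi_i^\delta:=\frac1N\sum_{j\neq i}K^\delta(y_i,y_j).
$$
Note that $\Phi_i$ is a function of $\cG$ and $\xi_i$, and that $\Phi^\delta_i$ is $\cF_s$-measurable.

\begin{lemma}\label{degree}
Let $\eta>0$. For all sufficiently small $\delta$, the event that $|\Phi_i-\Phi_i^\delta|>\eta$ for more than $\eta N$ indices is rare.
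\end{lemma}

\begin{proof}
By \eqref{ideal} we may work under $\Pid$, where the $y_i$ are independent with law $m$. Let $W:=K_N-K^\delta$. For fixed $\delta$ we have $\sup|W|=o(N)$ by Lemma \ref{small}. For $S\subset[N]$ put $\Psi_S(y):=N^{-1}\sum_{j\in S}W(y,y_j)$.

\emph{Step 1.} We show that for every $\eta'>0$ and small $\delta$, the event $\max_S\|\Psi_S\|_{L^1(m)}>\eta'$ is rare. Given the $y_j$, split $S$ into $S_1$ and $S_2$ by tossing fair coins. By \eqref{col}, the mean of $\|\Psi_{S_1}-\Psi_{S_2}\|^2_{L^2(m)}$ is at most $C_0\sup|W|/N=o(1)$. Hence there is a splitting such that, with $\psi:=\operatorname{sign}\Psi_{S_1}$,
$$
\|\Psi_S\|_{L^1(m)}\leq2\int\psi\Psi_{S_2}\dif m+o(1)\leq\frac2N\sum_{j\in S_2}U(y_j)+o(1),
$$
where $U(y_*):=|\int\psi(y)W(y,y_*)m(\dif y)|$. We have $U\leq C_0$ and $\int U\dif m\leq\|W\|_\square$. For fixed disjoint $S_1,S_2$, the function $U$ is independent of $(y_j)_{j\in S_2}$. So for every $\lambda>0$,
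$$
\Pid\Big(\sum_{j\in S_2}U(y_j)\geq\eta'N/3\Big)\leq\exp\big(-\lambda\eta'N/3+N\lambda\e^{\lambda C_0}\|W\|_\square\big).
$$
There are $3^N$ pairs $(S_1,S_2)$. Choose $\lambda$ large, and then $\delta$ small by Lemma \ref{cut}.

\emph{Step 2.} Suppose that the event of the lemma occurs. Choose $S\subset[N]$ by tossing fair coins. Given $i\notin S$, the variable $2\Psi_S(y_i)$ has mean $\Phi_i-\Phi_i^\delta$, and its variance is at most
$$
N^{-1}\sup|W|\,(\Phi_i+\Phi_i^\delta)\leq o(1)\big(|\Phi_i-\Phi_i^\delta|+2\sup K^\delta\big).
$$
By Chebyshev's inequality, for large $N$ each index with $|\Phi_i-\Phi_i^\delta|>\eta$ satisfies
\begin{align}\label{out}
i\notin S,\qquad|\Psi_S(y_i)|>\eta/4
\end{align}
with probability at least $1/3$. So there is an $S$ for which \eqref{out} holds for at least $\eta N/3$ indices. Now fix $S$ and condition on $(y_j)_{j\in S}$. If $\|\Psi_S\|_{L^1(m)}\leq\eta'<\eta/4$, the events \eqref{out} are independent and have probability at most $4\eta'/\eta$. Summing over $S$ and over the set of indices gives the bound $4^N(4\eta'/\eta)^{\eta N/3}$. Take $\eta'$ small and use Step 1.
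\end{proof}

\begin{proposition}\label{chaos}
\begin{enumerate}[{\rm(i)}]
\item Let $A\subset[N]$ be $\cF_s$-measurable. Let $\Sigma_A$ be the sum of $\varphi(t,X_i,V_i(t-),V_j(t-),\omega)$ over the ordered pairs $(i,j)$, with $i\in A$, whose first collisions after $s$ are with each other at a time $t\leq u$. For $\eta\in(0,1)$ and small $\delta$, with high probability
$$
\Sigma_A\leq\sum_{i\in A}(\Phi_i^\delta\wedge1)+3\eta N.
$$
\item For every $i$ and large $N$, $\bE\big[\1_{\{e_{ij}=0\text{ for all }j\}}\e^{\Phi_i}\,\big|\,\cF_s\big]\leq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Each $i$ contributes at most $1$ to $\Sigma_A$. By Proposition \ref{count}(i), $o(N)$ spheres collide in $(s,s+\ell]$, in probability. By the energy bound, $o(N)$ of the $y_i$ are not tame. Every remaining collision in $\Sigma_A$ contributes exactly $e_{ij}$. Let $\chi_i$ be the indicator of $\{i\in A,\ \Phi_i^\delta\leq1,\ \Phi_i\leq\Phi_i^\delta+\eta\}$, and let $\Xi:=\sum_{i\neq j}\chi_ie_{ij}$. By Lemma \ref{degree}, with high probability
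$$
\Sigma_A\leq\Xi+\#\{i\in A:\Phi_i^\delta>1\}+\eta N+o(N).
$$
Since $\chi_i$ depends only on $\cG$ and $\xi_i$,
$$
\bE[\Xi|\cG]=\sum_i\bE[\chi_i\Phi_i|\cG]\leq\sum_{i\in A,\ \Phi_i^\delta\leq1}\Phi_i^\delta+\eta N\leq2N.
$$
Given $\cG$, terms of $\Xi$ with disjoint pairs of indices are independent. If $(k,l)$ shares exactly one index with $(i,j)$, integrate first over the $\xi$ of the new index. Lemma \ref{small} then gives
$$\operatorname{Var}(\Xi|\cG)\leq(2+4N\varrho_N)\bE[\Xi|\cG]=o(N^2),$$
and (i) follows.

(ii) Given $\cG$ and $\xi_i$, the variables $e_{ij}\in[0,1]$, $j\neq i$, are independent, and their means add up to $\Phi_i$. So they all vanish with probability at most $\e^{-\Phi_i}$.
\end{proof}

\section{Application to the Boltzmann equation}

We record each collision twice, once for each ordering $(i,j)$ of its spheres, with weight $1/N$. Define three families of random measures.
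\begin{itemize}
\item $\Gamma^N_{n,n'}$ records $(t,X_i,V_i(t-),V_j(t-),\omega)$ when $i$ is $n$-old and $j$ is $n'$-old.
\item $J_n^{N,-}$ records $(t,Z_i^\#(t-))$ when $i$ is $n$-old.
\item $J_n^{N,+}$ records $(t,Z_i^\#(t+))$ when $i$ is $n$-lasting.
\end{itemize}
Each has mass at most $2^n$. Define the projections
$$\pi^-(t,x,v,v_*,\omega):=(t,x-tv,v),\qquad\pi^+(t,x,v,v_*,\omega):=(t,x-tv',v').$$

\subsection{Compactness}

By Proposition \ref{count}(i) there is a nondecreasing function $\varpi$, with $\varpi(0+)=0$, such that for each $h$ the following holds with high probability: at most $\varpi(h)N$ spheres collide in any interval of length $h$. In that case, for bounded Lipschitz $\psi$ and $|t-s|\leq h$,
$$
|\mu_t^{N\#}(\psi)-\mu_s^{N\#}(\psi)|\leq2\|\psi\|_\infty\varpi(h)+\operatorname{Lip}(\psi)N^{-1}\sum_i\Delta_i.
$$
Together with Lemma \ref{energy}, this shows that $\mu^N$ is tight, and that any limit $f$ satisfies
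\begin{align}\label{cont}
\|f^\#(t)-f^\#(s)\|_{TV}\leq2\varpi(h)\ \text{ for }|t-s|\leq h,\qquad\int|v|^2f(t)\leq E_0.
\end{align}
By \eqref{ideal} and Sanov's theorem, for each $t$ and $\eta>0$ it is rare that $\mu_t^N$ lies at distance at least $\eta$ from the closed set $\{H(\cdot|M)\leq\kappa+\eta\}$. Hence almost surely $H(f(t)|M)\leq\kappa$ for rational $t$. Lower semicontinuity extends this to all $t$. With \eqref{cont}, this proves Theorem \ref{main}(i).

The collision measures are tight as well. Indeed, each recorded velocity is within $\Delta_i$ of the velocity of its sphere $i$ at an endpoint of the cell, and there the energy is bounded. We pass to a subsequence along which $\mu^N$ and all these measures converge jointly in law, and we drop the index $N$ for the limits. By the definition of $\varpi$, no limit measure charges a single time. Statements about the limits below hold almost surely.

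The $\Gamma_{n,n'}$ increase in both indices, and the $J_n^\pm$ increase in $n$. Put $\Gamma_n:=\sup_{n'}\Gamma_{n,n'}$ and $\Gamma:=\sup_n\Gamma_n$. By Corollary \ref{iso}, for large $n'$ the inequalities
$$
\pi^-\Gamma^N_{n,n'}\leq J_n^{N,-}\leq\pi^-\Gamma^N_{n,n'},\qquad J_n^{N,+}\leq\pi^+\Gamma^N_{n',n'},\qquad\pi^+\Gamma^N_{n,n}\leq J_{n'}^{N,+}
$$
hold with high probability, up to errors of mass $2\eta$. Therefore
\begin{align}\label{flux}
J_n^-=\pi^-\Gamma_n,\qquad\sup_nJ_n^+=\pi^+\Gamma.
\end{align}
By Proposition \ref{count}(ii), $\Gamma_n$ does not charge $\{B=0\}$.

For $t$ in a cell $(s,u]$ of level $n$, define $g_n$ by
\begin{align}\label{gn}
g_n^\#(t):=f^\#(s)-J_n^-((s,t]\times\cdot).
\end{align}
By Lemma \ref{energy}(ii), $g_n(t)$ is the limit of the empirical measure at time $t$ of the spheres that have not collided in $(s,t]$. Thus $0\leq g_n^\#(t)\leq f^\#(s)\wedge f^\#(t)$. The functions $g_n$ increase with $n$, and $g_n(t)$ has mass at least $1-\varpi(T2^{-n})$. So $g_n\uparrow f$ almost everywhere. Counting the other spheres by their last collision gives
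\begin{align}\label{gain}
f^\#(u)=g_n^\#(u)+J_n^+((s,u]\times\cdot).
\end{align}
Finally, $\int Lf(t,x,v)\dif x\leq C(1+|v|)$ by \eqref{cont}, and hence
\begin{align}\label{Lf}
a(t,z):=\int_0^t(Lf)^\#(t',z)\dif t'<\infty\quad\text{for almost all }z=(x,v).
\end{align}

\subsection{The collision rate}

\begin{lemma}\label{stoss}
We have $\Gamma_n=B\,g_n(t,x,v)f(t,x,v_*)\dif t\dif x\dif v\dif v_*\dif\omega$. Moreover, for each cell $(s,u]$ of level $n$,
\begin{align}\label{surv}
g_n^\#(u)=f^\#(s)\,\e^{a(s)-a(u)}.
\end{align}
\end{lemma}

\begin{proof}
Fix the cell $(s,u]$, and let $R$, $\varphi$ and $b$ be as in Section 4. Divide the cell into cells $(s_k,s_{k+1}]$ of a level $n'$ with $T2^{-n'}\leq1/(12R)$. For $t\in(s_k,s_{k+1}]$, let $\tilde f(t)$ and $\tilde g(t)$ be obtained by free transport from $f(s_k)$ and $g_n(s_k)$, where $g_n(s)$ is read as $f(s)$. By \eqref{cont} and \eqref{gn}, $\tilde f\to f$ and $\tilde g\to g_n$ in $L^1(\dif t\dif x\dif v)$ as $n'\to\infty$. Put
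$$
\Phi_{(k)}(x,v):=\int_{s_k}^{s_{k+1}}\!\!\int b(t,x+tv,v,v_*)\tilde f(t,x+tv,v_*)\dif v_*\dif t.
$$
Let $\Phi_{(k)}^\delta$ be the same expression with $\tilde f$ convolved in $x$ with $\gamma_\delta$. Then $\Phi^\delta_{(k)}\to\Phi_{(k)}$ in $L^1$ as $\delta\to0$. Up to $O(1/N)$, the quantity $\Phi_i^\delta$ of Section 4 for the $k$th interval is $\Phi^\delta_{(k)}(Z_i^\#(s_k))$, computed with $\mu^N_{s_k}$ in place of $f(s_k)$. This expression is jointly continuous in the point and in the measure.

\emph{Step 1: upper bound.} Apply Proposition \ref{chaos}(i) on $(s_k,s_{k+1}]$, with $A$ the set of spheres that have not collided in $(s,s_k]$. Letting $N\to\infty$, then $\delta\to0$ and $\eta\to0$, we obtain
\begin{align}\label{up}
\int_{\{s_k<t\leq s_{k+1}\}}\varphi\dif\Gamma_{n,n'}\leq\int(\Phi_{(k)}\wedge1)\,g_n^\#(s_k)\dif z.
\end{align}
This holds simultaneously for a countable dense family of $\varphi$. Both sides are continuous under bounded pointwise convergence of $\varphi$. For the right side this is because $\Phi_{(k)}$ is finite almost everywhere even for $\varphi=\1_{O_R}$. So \eqref{up} holds for all Borel $\varphi$ with $0\leq\varphi\leq\1_{O_R}$. Dropping the truncation, we find that on $O_R$ the measure $\Gamma_{n,n'}$ has a density bounded by $B\tilde g(t,x,v)\tilde f(t,x,v_*)$.

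Let $n'\to\infty$ along a subsequence for which $\tilde f$ and $\tilde g$ converge almost everywhere, and then let $R\to\infty$. Since $\Gamma_{n,n'}$ increases and $\{B=0\}$ is not charged,
\begin{align}\label{up2}
\Gamma_n\leq B\,g_n(t,x,v)f(t,x,v_*).
\end{align}
By \eqref{flux}, $J_n^-$ has a density $j_n^-\leq(g_nLf)^\#$. From \eqref{gn} and \eqref{Lf}, for almost all $z$,
\begin{align}\label{ode}
g_n^\#(u)\e^{a(u)-a(s)}=f^\#(s)+\int_s^u\e^{a(t)-a(s)}\big((g_nLf)^\#-j_n^-\big)\dif t.
\end{align}

\emph{Step 2: lower bound.} Denote by $e^k_{ij}$ and $\Phi_{k,i}$ the quantities of Section 4 for the $k$th interval. They are $\cF_{s_{k+1}}$-measurable. Successive conditioning in Proposition \ref{chaos}(ii) gives
$$
\bE\Big[\1_{\{e^k_{ij}=0\text{ for all }k,j\}}\exp\Big(\sum_k\Phi_{k,i}\Big)\Big]\leq1.
$$
Let $A$ now be the set of spheres that do not collide in $(s,u]$, and let $\eta,\Lambda>0$. By Proposition \ref{count}(iv), if $n'$ is large, then with high probability all but $\eta N$ of the $i\in A$ have $e_{ij}^k=0$ for all $k,j$. Hence
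$$
\limsup_N\bE\,\frac1N\sum_{i\in A}\exp\Big(\Lambda\wedge\sum_k\Phi_{k,i}\Big)\leq1+\eta\e^\Lambda.
$$
By Lemma \ref{degree} we may replace the $\Phi_{k,i}$ by the corresponding $\Phi_i^\delta$, with an error that vanishes as $\delta\to0$. For $i\in A$, all the points $Z_i^\#(s_k)$ are within $\Delta_i$ of $Z_i^\#(u)$. Letting $N\to\infty$ and then $\delta\to0$, we get
$$
\bE\int\exp\Big(\Lambda\wedge\sum_k\Phi_{(k)}\Big)g_n^\#(u)\dif z\leq1+\eta\e^\Lambda.
$$
As $n'\to\infty$, the sum $\sum_k\Phi_{(k)}$ converges in $L^1$ to
$$\int_s^u\!\int b(t,x+tv,v,v_*)f(t,x+tv,v_*)\dif v_*\dif t.$$
We then let $\eta\to0$, $\varphi\uparrow\1_{\{B>0\}}$ and $\Lambda\to\infty$. The result is
$$
\bE\int g_n^\#(u)\e^{a(u)-a(s)}\dif z\leq1=\int f^\#(s)\dif z.
$$
The last integrand in \eqref{ode} is nonnegative, so it must vanish. This proves \eqref{surv} and $j_n^-=(g_nLf)^\#$. The two sides of \eqref{up2} therefore have the same finite mass, and they are equal.
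\end{proof}

\subsection{Proof of Theorem \ref{main}}

Tightness and (i) were proved above.

\medskip

(ii) Since $g_n\uparrow f$, Lemma \ref{stoss} gives $\Gamma=Bf(t,x,v)f(t,x,v_*)$ and $j_n^-\uparrow Q^-(f,f)^\#$. The involution $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$ preserves the measure $B\dif v\dif v_*\dif\omega$. So $\pi^+\Gamma$ has the density $Q^+(f,f)^\#$. By \eqref{flux}, the measures $J_n^+$ have densities $j_n^+\uparrow Q^+(f,f)^\#$. Adding \eqref{gn} and \eqref{gain} over the cells, we obtain, for each dyadic time $t$ and large $n$,
\begin{align}\label{bal}
f^\#(t)+\int_0^tj_n^-\dif t'=f_0+\int_0^tj_n^+\dif t'.
\end{align}
By \eqref{gain} and \eqref{surv}, $f^\#(u)\geq f^\#(s)\e^{a(s)-a(u)}$ for every cell. Iterating, $f^\#(s)\leq f^\#(T)\e^{a(T)}$ for all dyadic $s$. The same bound follows for $g_n^\#$, and so
$$
\int_0^Tj_n^-\dif t\leq f^\#(T)\,a(T)\e^{a(T)}<\infty
$$
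for almost all $z$, uniformly in $n$. Monotone convergence in \eqref{bal} shows that both $Q^\pm(f,f)^\#$ are integrable in time for almost all $z$, and that $f^\#(t)=f_0+\int_0^tQ(f,f)^\#\dif t'$. By \eqref{cont} this extends from dyadic times to all times. Thus $f$ is a mild solution.

For almost all $z$, the function $\log(1+f^\#)$ is absolutely continuous in time, with derivative $(Q(f,f)/(1+f))^\#$. In particular,
$$
\int_0^T\Big(\frac{Q^+(f,f)}{1+f}\Big)^\#\dif t\leq\log(1+f^\#(T))+a(T),\qquad\frac{Q^-(f,f)}{1+f}\leq Lf.
$$
Both right sides are locally integrable, and \eqref{ren} follows.

\medskip

(iii) We use a weak--strong argument of the kind introduced by Lions \cite{Li}. Let $w(v):=1+|v|^2$. The bound on $\bar f$ makes $wQ^\pm(\bar f,\bar f)$ integrable, so $\bar f$ conserves mass and energy. By Lemma \ref{energy}(i), $\int wf(t)\leq\int wf_0=\int w\bar f(t)$. With $\phi:=(\bar f-f)_+$, this means
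\begin{align}\label{pm}
\int w(f-\bar f)_+\dif x\dif v\leq\int w\phi\dif x\dif v.
\end{align}
Since $f\geq\bar f-\phi\geq0$, we have $Q^+(\bar f,\bar f)-Q^+(f,f)\leq Q^+(\phi,\bar f)+Q^+(\bar f,\phi)$. On $\{\bar f>f\}$ we also have $fLf-\bar fL\bar f\leq-\phi L\bar f+\bar fL(f-\bar f)_+$. Therefore, along almost every characteristic,
$$
\partial_t\phi^\#\leq\big(Q^+(\phi,\bar f)+Q^+(\bar f,\phi)-\phi L\bar f+\bar fL(f-\bar f)_+\big)^\#.
$$
Multiply by $w$ and integrate. Because $w(v')+w(v_*')=w(v)+w(v_*)$, the first three terms together give
$$\int Bw(v_*)\phi(v)\bar f(v_*)\dif\omega\dif v\dif v_*\dif x\leq C\int w\phi\dif x\dif v.$$
By \eqref{pm}, the last term obeys the same bound. Gronwall's inequality yields $\phi=0$. Since $f$ and $\bar f$ have the same mass, $f=\bar f$. The limit is thus unique and deterministic, and the whole sequence converges in probability. \qed

\end{document}
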